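\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\tot}[1]{[\![#1]\!]}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title[A subexponential structure theorem]{A subexponential structure theorem for Boolean functions of small total influence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The known structure theorems describe a Boolean function of total influence $I$ by an object of size exponential in $I$, and so they stop at $I\approx\log n$. We prove a structure theorem on the $p$-biased cube, uniform in $p$ and $n$, in which the size is $\exp(I^{1/2+o(1)})$.

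For the uniform measure it follows that every Boolean function is close to a decision list of width $\exp(I^{1/2+o(1)})$, and to a depth-three circuit of size $\exp\exp(I^{1/2+o(1)})$. The exponent $1/2$ is optimal in both statements. For increasing properties we obtain a criterion for the threshold to have relative width $(\log n)^{-2+o(1)}$.
\end{abstract}

\maketitle

\noindent{\sc Keywords:} influence, threshold, decision list, bounded-depth circuit.

\section{Introduction}

The total influence of a Boolean function measures the size of its boundary. For an increasing property it also measures, by the formula of Margulis and Russo, how quickly the property appears as the density grows. One would therefore like to know what a function of total influence $I$ can look like.

For bounded $I$ this is now well understood. Under the uniform measure the function is close to a junta on $e^{O(I)}$ coordinates \cite{F98}. The biased case was treated by Friedgut for graph properties \cite{F99}, and by Bourgain \cite{B99} and Hatami \cite{H} in general. Hatami approximates the function by a pseudo-junta of size $e^{O(I^2)}$. Building on this, Liu and Meng \cite{LM} proved Friedgut's conjecture on narrow DNFs. Filmus and Minzer \cite{FM} then showed that every function is close to a decision list with positive rules of width $e^{O(I)}$, and that this width is optimal for such lists.

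All of these theorems are empty when $I$ is a large multiple of $\log n$. Kelman, Kindler, Lifshitz, Minzer and Safra \cite{KKLMS} call this the logarithmic barrier. They crossed it for the Fourier spectrum, but to our knowledge no combinatorial description of general functions was known beyond it. The natural candidate was a converse to Boppana's bound \cite{Bop} on the influence of shallow circuits. It was proposed by Benjamini, Kalai and Schramm \cite{BKS}, and in weaker forms by O'Donnell, Kalai and Hatami. These conjectures were refuted in \cite{OW,RST}.

We prove a structure theorem that remains nontrivial for $I$ up to $(\log n)^{2-o(1)}$, at every density. For the uniform measure it gives the correct converse to Boppana's theorem at depth three.

\subsection{Notation and definitions}
Throughout, $0<p\le\frac12$, $\sigma^2:=p(1-p)$, and $\mu$ is the $p$-biased measure on $\{0,1\}^n$. We identify points with subsets of $[n]$. Implied constants are absolute unless a subscript says otherwise. Two Boolean functions are \emph{$\epsilon$-close} if they differ on a set of measure at most $\epsilon$.

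Let $\partial_ig(x):=g(x\cup\{i\})-g(x\setminus\{i\})$ and $\partial_T:=\prod_{i\in T}\partial_i$. As in \cite{H}, the \emph{influence} $I_f(i)$ of coordinate $i$ on $f:\{0,1\}^n\to\{0,1\}$ is the probability that $f$ changes when $x_i$ is resampled. Thus $I_f(i)=2\sigma^2\E|\partial_if|$. The \emph{total influence} is $I_f:=\sum_iI_f(i)$. We write $T_\rho g(x)$ for the expected value of $g$ after each coordinate of $x$ is resampled independently with probability $1-\rho$. Note that $\partial_iT_\rho g=\rho T_\rho\partial_ig$.

\section{Main results}

We begin with an example on which the exponential bounds give little.

\begin{example}\label{ex:iso}
Let $f$ be the property that a graph on $N$ vertices has no isolated vertex, and let $p=\log N/N$. Then $I_f$ has order $\log N$, so $e^{O(I_f)}$ is a power of $N$. Yet the boundary of $f$ is simple: an edge $uv$ can matter only if $u$ or $v$ has no other edge.
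\end{example}

The reason for an edge to matter is here the absence of certain small configurations. We allow both presence and absence.

\begin{definition}
An event $A$ is \emph{$k$-local} if
\[
A=\{x:x_U=a\}\cap D,\qquad D=\{x: T\not\subseteq x\text{ for all }T\in\cN\},
\]
where $|U|\le k$, $a\in\{0,1\}^U$, the members of $\cN$ are subsets of $[n]\setminus U$ of size at most $k$, and $\mu(D)\ge e^{-k}$. It \emph{involves} the coordinates that lie in $U$ or in a member of $\cN$. If $\cN=\emptyset$, then $A$ is a \emph{subcube}.
\end{definition}

\begin{definition}
A \emph{$k$-guard} is a sequence $\cA_1,\dots,\cA_n$, where $\cA_i$ is a family of $k$-local events that do not involve $i$, such that
\[
p\sum_{i=1}^n\sum_{A\in\cA_i}\mu(A)\le k .
\]
Put $\Omega_i:=\bigcup_{A\in\cA_i}A$. Given $x,y\in\{0,1\}^n$, the \emph{sweep} is the sequence $x=z^0,z^1,\dots,z^n=:z$ defined as follows. If $z^{i-1}\in\Omega_i$, then $z^i=z^{i-1}$. Otherwise $z^i$ is obtained from $z^{i-1}$ by replacing its $i$-th coordinate by $y_i$. The guard \emph{$\epsilon$-controls} $f$ if $\Pr[f(x)\ne f(z)]\le\epsilon$ for independent $x,y\sim\mu$.
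\end{definition}

Since $\Omega_i$ does not depend on coordinate $i$, each $z^i$ has distribution $\mu$ and is independent of $y_{i+1},\dots,y_n$. Call step $i$ \emph{active} if $z^{i-1}\in\Omega_i$ and $x_i\ne y_i$. The points $z$ and $y$ differ exactly at the active steps, and
\begin{equation}\label{eq:active}
\E[\text{number of active steps}]=2\sigma^2\sum_i\mu(\Omega_i)\le2k.
\end{equation}
So after fixing a good $y$, a controlled function is essentially determined by $O(k)$ coordinates of $x$, which are found one after another by local events. In Example~\ref{ex:iso} the events ``$u$ has no edge other than $uv$'' and ``$v$ has no edge other than $uv$'' form an $O(\log N)$-guard that $0$-controls $f$.

A guard forces small influence, up to approximation.

\begin{proposition}\label{prop:direct}
If a $k$-guard $\epsilon$-controls $f$, where $k\ge1$, then $f$ is $3\epsilon$-close to a function of total influence $O(k^3)$.
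\end{proposition}

\begin{proof}
Let $A=\{x_U=a\}\cap D$ be $k$-local. For independent $x,y\sim\mu$, choosing each coordinate from $x$ or from $y$ turns $1_D$ into a CNF of width at most $k$ on the uniform cube. Its mean $\nu$ has expectation $\mu(D)$, and its average sensitivity has expectation $I_{1_D}$. Such a CNF has Fourier weight $O(e^{-\Omega(s/k)})$ above level $s$ \cite{M}, and total weight $\nu$. So its average sensitivity is $O(k\nu\log(e/\nu))$. By concavity $I_{1_D}=O(k^2\mu(D))$, and hence $I_{1_A}=O(k^2\mu(A))$.

Put $h_y(x):=f(z)$. Resample $x_j$ and run the two sweeps with the same $y$. The probability that they first treat a coordinate differently at step $i<j$ is at most $2\sigma^2\sum_{A\in\cA_i}I_{1_A}(j)$. The probability that this never happens and they still fail to merge at step $j$ is at most $2\sigma^2\mu(\Omega_j)$. Summing over $j$ gives $\E_yI_{h_y}=O(k^3)$, and Markov's inequality provides a suitable $y$.
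\end{proof}

Our main result is the inverse statement, with a subexponential bound.

\begin{theorem}[Main Theorem]\label{thm:main}
There is an absolute constant $C$ such that the following holds. Let $f:\{0,1\}^n\to\{0,1\}$ and $0<\epsilon\le\frac12$, and put
\[
K:=\frac{I_f+1}{\epsilon},\qquad k:=\exp\bigl(C\sqrt K\log^2K\bigr).
\]
Then some $k$-guard $\epsilon$-controls $f$. If $p=\frac12$, all of its events can be taken to be subcubes.
\end{theorem}

We deduce this from a statement about the boundary of a smoothed copy of $f$.

\begin{theorem}[Main Theorem, boundary form]\label{thm:boundary}
In the setting of Theorem~\ref{thm:main}, let $\rho:=1-\frac1{100K}$ and $F:=T_\rho f$. Then $\|f-F\|_2^2\le\epsilon/200$, and there is a $k$-guard, consisting of subcubes if $p=\frac12$, with
\[
\sigma^2\sum_{i=1}^n\E\bigl[(\partial_iF)^2\,1_{[x\notin\Omega_i]}\bigr]\le\frac{\epsilon}{100}.
\]
\end{theorem}

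\subsection{The uniform measure}
A \emph{decision list of width $w$} is a sequence of rules, each consisting of a conjunction of at most $w$ literals and an output bit. It returns the bit of the first rule that is satisfied, and $0$ if there is none. Unlike in \cite{FM}, negated variables are allowed.

\begin{corollary}\label{cor:list}
Let $p=\frac12$, and let $f,\epsilon,K$ be as in Theorem~\ref{thm:main}. Then $f$ is $\epsilon$-close to a decision list of width $\exp(O(\sqrt K\log^2K))$. This list is computed by depth-three circuits of size $\exp\exp(O(\sqrt K\log^2K))$, with either choice of top gate.
\end{corollary}

\begin{proof}
Take a $k$-guard of subcubes that $\epsilon/4$-controls $f$. Let $V(x)$ be the set of active steps. By (\ref{eq:active}) and Markov's inequality we can fix $y$ with $\Pr_x[f(x)\ne f(z)]\le3\epsilon/4$ and $\E_x|V(x)|\le6k$. Then $|V(x)|\le v:=24k/\epsilon$ except with probability $\epsilon/4$.

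Once $V(x)\cap[i-1]$ is given, the first $i-1$ coordinates of $z^{i-1}$ are known and the others are those of $x$. So the statement that step $i$ is active becomes a DNF in $x$ of width at most $k+1$. For each $V$ with $|V|\le v$, and for each way of choosing for every $i\in V$ one term of the DNF given by $V\cap[i-1]$, make a rule. Its condition is the conjunction of the chosen terms, and its output is $f(y\triangle V)$. Put the rules of $V$ before those of $V'$ if $\min(V\triangle V')\in V$.

If $|V(x)|\le v$, then $x$ satisfies a rule of $V(x)$. It satisfies no rule of an earlier set $V$, since otherwise step $\min(V\triangle V(x))$ would be active. Hence the list returns $f(z)$. Its width is at most $w:=v(k+1)$.

Each subcube of the guard has measure at least $2^{-k}$, so there are at most $2k2^k$ of them. The rules therefore use $2^{O(k)}$ coordinates, and at most $2^{O(kw)}$ distinct conditions. A decision list is the OR, over its rules with output $1$, of the CNF saying that this rule is the first to be satisfied. Applying this to the negated list gives the other top gate.
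\end{proof}

At depth two, size $\exp\exp(\Theta(I_f))$ is sufficient by \cite{F98} and can be necessary by \cite{OW}. At depth three the lower bound of Rossman, Servedio and Tan matches our exponent.

\begin{proposition}\label{prop:lower}
For arbitrarily large $I$ there is a function $f$ on the uniform cube with $I_f\le I$, such that every depth-three circuit that is $\frac15$-close to $f$ has size $\exp\exp(\Omega(\sqrt I))$, and every decision list that is $\frac15$-close to $f$ has width $\exp(\Omega(\sqrt I))$.
\end{proposition}

\begin{proof}
By \cite[Theorem 7]{RST}, for arbitrarily large $N$ there is a read-once depth-three formula $g$ on $N$ variables such that every depth-three circuit with the opposite top gate and size at most $2^{N^{1/12}}$ agrees with $g$ on at most a $\frac12+o(1)$ fraction of inputs. Let $f(x_0,x):=x_0\oplus g(x)$. By \cite{Bop}, $I_f=O(\log^2N)$. Whatever its top gate, a depth-three circuit of that size errs on a $\frac12-o(1)$ fraction of one of the halves $x_0=0$ and $x_0=1$. Finally, a decision list of width $w$ is a depth-three circuit of size $N^{O(w)}$.
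\end{proof}

\subsection{Increasing set properties}
Keevash, Lifshitz, Long and Minzer \cite{KLLM}, sharpening \cite{B99}, showed that the probability of a roughly balanced increasing property can be raised by $e^{-O(I_f)}$ by fixing $O(I_f)$ coordinates, and that this is best possible. If larger sets and local obstructions are allowed, the exponent drops to about $\sqrt{I_f}$.

\begin{corollary}\label{cor:mono}
Let $f$ be increasing and nonconstant, and let $K:=(I_f+1)/\Var f$. For some $k=\exp(O(\sqrt K\log^2K))$, one of the following holds.
\begin{itemize}
\item[(i)] There is a set $U$ with $|U|\le k$ and $\E[f\mid U\subseteq x]\ge\E f+1/k$.
\item[(ii)] There is a family of sets of size at most $k$ such that the event $D$ that $x$ contains none of them satisfies $\mu(D)\ge e^{-k}$ and $\E[f\mid D]\le\E f-1/k$.
\end{itemize}
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:boundary} with $\epsilon=\Var f$. We have $\sigma^2\sum_i\E(\partial_iF)^2\ge\Var F\ge3\epsilon/4$ and $0\le\partial_iF\le1$. Hence $\sigma^2\sum_i\sum_{A\in\cA_i}\E[1_A\partial_iF]\ge\epsilon/2$. So some $A=\{x_U=a\}\cap D$ in some $\cA_i$ satisfies
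\[
\E[F\mid A,\,x_i=1]-\E[F\mid A,\,x_i=0]\ge\frac{\epsilon}{2k}.
\]
Let $B_1:=\{U\cup\{i\}\subseteq x\}$ and $B_0:=D\cap\{x_{U\cup\{i\}}=0\}$. By monotonicity and Harris's inequality, $\E[F\mid B_1]-\E[F\mid B_0]\ge\epsilon/2k$. For a monotone event $B$, the derivative
\[
\frac{d}{d\rho}\Cov(T_\rho f,1_B)=\sigma^2\sum_j\E[T_\rho\partial_jf\cdot\partial_j1_B]
\]
is nonnegative if $B$ is increasing and nonpositive if $B$ is decreasing. Hence $\E[f\mid B_1]-\E[f\mid B_0]\ge\epsilon/2k$ as well. As $\mu(B_0)\ge e^{-k}2^{-k-1}$, the corollary follows after enlarging $k$.
\end{proof}

The Margulis--Russo formula reads $2\sigma^2\frac{d}{dp}\E f=I_f$. Suppose that $\E f$ grows from $\alpha$ to $1-\alpha$ on $[p_0,p_1]\subseteq(0,\frac12]$, and that for a given large $k$ both (i) and (ii) fail throughout this interval. Then
\[
\log\frac{p_1}{p_0}=O_\alpha\left(\frac{(\log\log k)^4}{\log^2k}\right).
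\]

\section{The Walsh expansion}

Write $g=\sum_Sg_S$, where $g_S(x)=\E[\partial_Sg]\prod_{j\in S}(x_j-p)$. The functions $g_S$ are orthogonal, and
\[
T_\rho g=\sum_S\rho^{|S|}g_S,\qquad \sigma^2\sum_i\|\partial_ig\|_2^2=\sum_S|S|\,\|g_S\|_2^2.
\]
For Boolean $f$ the last sum equals $I_f/2$. We use Bourgain's square function inequality (\cite{B80}; see also \cite{B99} and \cite[Section 10.4]{OD}). It states that for an absolute constant $B$, every real function $g$ and every $s\ge1$,
\begin{equation}\label{eq:sq}
\Bigl\|\Bigl(\sum_{|S|\le s}g_S^2\Bigr)^{1/2}\Bigr\|_\theta\le B^s\|g\|_\theta\qquad\text{for }\theta\in\{\tfrac43,4\}.
\end{equation}
For $\theta=2$ the inequality holds with constant $1$. By interpolation it holds for $\theta=2-\alpha$, $0\le\alpha\le\frac23$, with constant $2B^{3\alpha s/2}$.

The next lemma implies that coefficients of degree at most $d$ and size below $e^{-Cd\log^2d}$ carry little weight. The corresponding step of \cite{H} uses the threshold $e^{-Cd^2}$, which would be too small for us. For the uniform measure a bound of this kind is the main result of \cite{KKLMS}. The proof by repeated halving is close to theirs and to the proofs of polynomial Bohnenblust--Hille inequalities \cite{PT,Iv}.

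\begin{lemma}\label{lem:BH}
Let $\alpha_j:=2/(2^{j+2}-1)$. There are constants $M_j=e^{O(j^2)}$ such that every Boolean $f$ satisfies
\[
\sum_{1\le|S|\le2^j}\E|f_S|^{2-\alpha_j}\le M_jI_f .
\]
\end{lemma}

\begin{proof}
We have $|f_{\{i\}}|\le1$ and $\E|f_{\{i\}}|\le I_f(i)$. So the singletons contribute at most $I_f$ for every $j$, and we can take $M_0=1$.

Let $j\ge1$, $s:=2^j$, $\alpha:=\alpha_{j-1}$ and $\beta:=\alpha_j$. Then $\beta/(2-\beta)=\alpha/4$ and $\alpha s\le2$. For real $a$ and $w>0$,
\begin{equation}\label{eq:elem}
|a|^{2-\beta}\le w+a^2w^{-\alpha/4},
\end{equation}
because $|a|^{2-\beta}\ge w$ implies $|a|^\beta\ge w^{\alpha/4}$.

Fix a partition $[n]=P\cup Q$ and a point $x$. Consider the matrix with entries $f_{S\cup T}(x)$, where $S\subseteq P$ and $T\subseteq Q$ are nonempty and have size at most $s/2$. Let $R_S$, $C_T$ and $Z$ be the sums of the squares of the entries in row $S$, in column $T$, and in the whole matrix. Apply (\ref{eq:elem}) to each nonzero entry with $w=B^{-4s}R_SC_T$, and use $(R_SC_T)^{-\alpha/4}\le R_S^{-\alpha/2}+C_T^{-\alpha/2}$. This gives
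\begin{equation}\label{eq:matrix}
\sum_{S,T}|f_{S\cup T}|^{2-\beta}\le B^{-4s}Z^2+B^{\alpha s}\Bigl(\sum_SR_S^{1-\alpha/2}+\sum_TC_T^{1-\alpha/2}\Bigr).
\end{equation}
By (\ref{eq:sq}), $B^{-4s}\E Z^2\le\|f-\E f\|_4^4\le\Var f\le I_f$.

The function $r_S:=\sum_{T\subseteq Q}f_{S\cup T}$ is the $S$-component of the Boolean function $x_P\mapsto f(x_P,x_Q)$. For fixed $x_P$, the interpolated form of (\ref{eq:sq}) in the variables $x_Q$ gives $\E R_S^{1-\alpha/2}=O(\E|r_S|^{2-\alpha})$. By the induction hypothesis, applied for each $x_Q$,
\[
\sum_S\E R_S^{1-\alpha/2}=O\Bigl(M_{j-1}\sum_{i\in P}I_f(i)\Bigr).
\]
The columns are treated in the same way. So the left side of (\ref{eq:matrix}) has expectation $O(M_{j-1}I_f)$.

Under a uniformly random partition, a set of size between $2$ and $s$ is split as evenly as possible with probability at least $1/(s+1)$, and it then appears in the matrix. Hence we can take $M_j=O(2^jM_{j-1})$.
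\end{proof}

We also need a standard estimate for self-normalized sums. Here $a_+:=\max(a,0)$.

\begin{lemma}\label{lem:self}
Let $\xi_j$ be independent with mean $0$ and variance $\gamma$. Let $M:=\sum_ja_j\xi_j$ and $V:=\sum_ja_j^2(\xi_j^2+\gamma)$, where the $a_j$ are real numbers. For every $t>0$,
\[
\E(M^2-tV)_+\le8e^{-t/2}\,\E M^2.
\]
\end{lemma}

\begin{proof}
Let $\xi'$ be an independent copy of $\xi$, and put $M':=\sum a_j(\xi_j-\xi_j')$ and $V':=\sum a_j^2(\xi_j-\xi'_j)^2$. Their conditional expectations given $\xi$ are $M$ and $V$. By convexity it suffices to bound $\E(M'^2-tV')_+$. Given the numbers $|\xi_j-\xi_j'|$, the signs are independent and uniform, so Hoeffding's inequality gives $\Pr[M'^2>vV']\le2e^{-v/2}$. Integrating over $v\ge t$ gives $4e^{-t/2}V'$, and $\E V'=2\E M^2$.
\end{proof}

\section{Proof of the Main Theorem}

The set on which $\partial_iF$ is large is usually very rare. We must cover it by local events while increasing its measure by a factor of at most $k$. In Steps I and II we replace $\partial_iF$ by a polynomial of which only about $e^K$ monomials are nonzero at a typical point. In Step III we sample about $e^{\sqrt K}$ of these monomials. The part of the polynomial that uses only the sampled variables is local. Any other variable lies in a small fraction of the monomials, and Lemma~\ref{lem:self} removes one such variable at a cost of $K^{O(1)}$. After about $\sqrt K$ rounds nothing is left. Steps IV and V turn the outcome into a guard, and Step VI analyses the sweep.

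Put $\delta:=10^{-4}\epsilon$, and note that $K\ge2$ and $1/\delta=O(K)$. The constants chosen below will satisfy
\[
\begin{array}{lll}
d=O(K\log K), & H=O(K\log^3K), & m,\,t,\,\Gamma=K^{O(1)},\\[2pt]
r=\lceil\sqrt K\log K\rceil,\quad & \ell=\exp(O(\sqrt K\log^2K)),\quad & \Gamma^r=\exp(O(\sqrt K\log^2K)).
\end{array}
\]
For random variables $X_1,\dots,X_n$ we write $\tot{X_i}:=\sigma^2\sum_i\E X_i$.

\subsection{Step I: Pruning the expansion}
Since $(1-\rho^{|S|})^2\le(1-\rho)|S|$, we have $\|f-F\|_2^2\le(1-\rho)I_f/2\le\epsilon/200$. Since $\partial_iF=\rho T_\rho\partial_if$,
\begin{equation}\label{eq:L1}
\tot{|\partial_iF|}\le I_f/2\le K.
\end{equation}
Let $d=2^j\ge2$ be the least power of two with $\rho^{2d}K\le\delta$. Define $\eta<1$ by $dM_jK\eta^{1/(2d)}=\delta$, so that $\log(1/\eta)=O(K\log^3K)$. Put $c_S:=\E\partial_Sf$ and
\[
\cS:=\{S:1\le|S|\le d,\ |c_S|\ge\eta\},\qquad g:=\sum_{S\in\cS}\rho^{|S|}f_S .
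\]
If $|c_S|<\eta$, then $|f_S|<\eta$ everywhere, so $f_S^2\le\eta^{1/(2d)}|f_S|^{2-\alpha_j}$. By Lemma~\ref{lem:BH} and the choice of $d$,
\begin{equation}\label{eq:prune}
\tot{(\partial_iF-\partial_ig)^2}=\sum_{S\notin\cS}|S|\rho^{2|S|}\|f_S\|_2^2\le2\delta .
\end{equation}

\subsection{Step II: Sprinkling}
This step is a variant of the passage to conjunctions in \cite{FM}. It changes nothing when $p=\frac12$.

Choose $m\ge2$ with $((1+2/m)^d-1)K\le\delta$ and $m=K^{O(1)}$. Let $q:=\min(1,mp)$, and let $Y\subseteq[n]$ be a $q$-biased random set independent of $x$. Put
\[
u_j:=x_j-\frac pq1_{[j\in Y]},\qquad W:=x\cup Y,\qquad \psi_i:=\sum_{S\in\cS,\ S\ni i}\rho^{|S|}c_S\,u^{S\setminus\{i\}},
\]
where $u^T:=\prod_{j\in T}u_j$. We have $|u_j|\le1$, $\E[u_j\mid x]=x_j-p$, and
\[
\E u_j^2=\sigma^2+p^2(1-q)/q\le(1+2/m)\sigma^2.
\]
Hence $\E[\psi_i\mid x]=\partial_ig$, and by orthogonality $\tot{(\psi_i-\partial_ig)^2}\le((1+2/m)^d-1)I_f/2\le\delta$. With (\ref{eq:prune}) this gives
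\begin{equation}\label{eq:psi}
\tot{(\partial_iF-\psi_i)^2}\le3\delta,\qquad\tot{\psi_i^2}\le K .
\end{equation}

Let $\E_W$ denote conditional expectation given $W$. Since $u_j=0$ for $j\notin W$, the variables $u_j$ with $j\in W$ are, given $W$, independent with mean $0$ and a common variance $\gamma\le1$. The number $\gamma$ does not depend on $W$.

Consider a multilinear polynomial $\varphi=\sum_Tb_Tu^T$. Call the sets $T$ with $b_T\ne0$ its \emph{monomials}, and call a monomial \emph{present} if it is contained in $W$. Let $N_\varphi$ be the number of present monomials. Note that $\E_W\varphi^2=\sum_{T\subseteq W}b_T^2\gamma^{|T|}$.

The density $\bar q$ of $W$ satisfies $\sigma^2\le\bar q\le4m\sigma^2$. Also $\sum_{S\supseteq T}c_S^2\sigma^{2|S\setminus T|}=\|\partial_Tf\|_2^2\le4^{|T|}$. Therefore, for every $T\subseteq[n]$,
\[
\sum_{S\in\cS,\ S\supseteq T}\bar q^{\,|S\setminus T|}\le(16m)^d\eta^{-2}=:e^H .
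\]
Let $V\subseteq[n]$. Grouping the monomials of $\psi_i$ by their intersection with $V$ gives the first of the following bounds, and the case $T=\emptyset$ gives the second:
\begin{equation}\label{eq:count}
\E[N_{\psi_i}\mid V\subseteq W]\le2^{|V|}e^H,\qquad\tot{N_{\psi_i}}\le de^H .
\end{equation}

\subsection{Step III: The main step}
Let $r:=\lceil\sqrt K\log K\rceil$. Choose $t\ge1$ with $t=K^{O(1)}$ so that $\Gamma:=60dt$ satisfies $e^{-t/2}\Gamma^rK\le\delta$. Let $\ell$ be the least positive integer with
\[
2^de^HK\,(\Gamma d/\ell)^r\le\delta .
\]

Let $\varphi=\sum_Tb_Tu^T$ have degree at most $d$. Let $\pi$ be a uniformly random linear order on the subsets of $[n]$, and let $R$ be a $\frac1d$-biased random subset of $[n]$. They are independent of each other and of $(x,Y)$. The \emph{list} of $\varphi$ consists of its first $\ell$ present monomials in the order $\pi$, or of all of them if there are fewer. Let $L$ be the union of the list. For $T\not\subseteq L$, put $j(T):=\min(T\setminus L)$ and
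\[
\kappa_T:=\Pr_R[T\cap R=\{j(T)\}]=\tfrac1d(1-\tfrac1d)^{|T|-1}\ge\tfrac1{ed}.
\]
Define
\[
\varphi^L:=\sum_{T\subseteq L}b_Tu^T,\qquad
\varphi_j:=\sum_{\substack{T\not\subseteq L,\ j(T)=j\\ T\cap R=\{j\}}}\frac{b_T}{\kappa_T}\,u^{T\setminus\{j\}}\quad(j\in R).
\]
The polynomials $\varphi_j$ contain no variable of $R$, and
\begin{equation}\label{eq:split}
\varphi=\varphi^L+\E_R\,M,\qquad\text{where } M:=\sum_{j\in R\cap W}u_j\varphi_j .
\end{equation}
Here and below, $\E_R$ and $\E_{\pi,R}$ average over the indicated variables only. Define nonnegative functions of $(x,Y)$ by $G_0[\varphi]:=0$ and
\begin{equation}\label{eq:G}
G_{h+1}[\varphi]:=\E_{\pi,R}\Bigl[2(\varphi^L)^2+2t\sum_{j\in R\cap W}(u_j^2+\gamma)\,G_h[\varphi_j]\Bigr].
\end{equation}
For fixed $W$, the function $G_h[\varphi]$ depends only on those $u_j$ that occur in $\varphi$.

\begin{lemma}\label{lem:dom}
For every $h\ge0$, every $W$ and every $\varphi$ of degree at most $d$,
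\begin{align*}
\E_WG_h[\varphi]&\le\Gamma^h\,\E_W\varphi^2,\\
\E_W(\varphi^2-G_h[\varphi])_+&\le\bigl(e^{-t/2}\Gamma^h+N_\varphi(\Gamma d/\ell)^h\bigr)\,\E_W\varphi^2 .
\end{align*}
\end{lemma}

\begin{proof}
We use induction on $h$. The case $h=0$ holds because $\varphi$ vanishes when $N_\varphi=0$.

Let $\omega_j\ge0$ be numbers that do not depend on $R$. The definition of $\varphi_j$ gives
\begin{equation}\label{eq:children}
\E_R\sum_{j\in R\cap W}\omega_j\,\gamma\,\E_W\varphi_j^2\le ed\sum_{T\subseteq W,\ T\not\subseteq L}\omega_{j(T)}\,b_T^2\gamma^{|T|}.
\end{equation}
Given $W,\pi,R$, the factor $u_j^2+\gamma$ has mean $2\gamma$ and is independent of the pair $(\varphi_j,G_h[\varphi_j])$. So (\ref{eq:children}) with $\omega_j=1$ gives
\[
\E_WG_{h+1}[\varphi]\le(2+4edt\,\Gamma^h)\E_W\varphi^2\le\Gamma^{h+1}\E_W\varphi^2.
\]

For the second bound put $V:=\sum_{j\in R\cap W}(u_j^2+\gamma)\varphi_j^2$. By (\ref{eq:split}) and convexity, $\varphi^2\le\E_{\pi,R}[2(\varphi^L)^2+2M^2]$. Hence
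\[
(\varphi^2-G_{h+1}[\varphi])_+\le\E_{\pi,R}\Bigl[2(M^2-tV)_++2t\sum_{j\in R\cap W}(u_j^2+\gamma)(\varphi_j^2-G_h[\varphi_j])_+\Bigr].
\]

\noindent\emph{The first term.} Fix the variables outside $R$ and apply Lemma~\ref{lem:self}. By (\ref{eq:children}), the conditional expectation of this term is at most $16ed\,e^{-t/2}\,\E_W\varphi^2$.

\smallskip
\noindent\emph{The second term.} We may assume $N_\varphi\ge1$. Let $N_j$ be the number of present monomials of $\varphi$ that contain $j$. Then $N_{\varphi_j}\le N_j$ for $j\in R\cap W$. The list is a uniform sample without replacement from the present monomials, so
\[
N_j\Pr_\pi[j\notin L]\le N_j(1-N_j/N_\varphi)^\ell\le N_\varphi/\ell .
\]
As $j(T)\in T\setminus L$, every present monomial $T$ satisfies $\E_\pi[N_{j(T)}1_{[T\not\subseteq L]}]\le dN_\varphi/\ell$. Now use the induction hypothesis, and (\ref{eq:children}) with $\omega_j=e^{-t/2}\Gamma^h+N_j(\Gamma d/\ell)^h$. The conditional expectation of the second term is at most
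\[
4edt\Bigl(e^{-t/2}\Gamma^h+\frac{dN_\varphi}{\ell}\Bigl(\frac{\Gamma d}{\ell}\Bigr)^h\Bigr)\E_W\varphi^2 .
\]
Since $16ed+4edt\le\Gamma$, the two bounds together prove the lemma.
\end{proof}

Put $G_i:=G_r[\psi_i]$. Writing $b_T$ for the coefficients of $\psi_i$, we get from (\ref{eq:count})
\[
\E\bigl[N_{\psi_i}\E_W\psi_i^2\bigr]=\sum_Tb_T^2(\bar q\gamma)^{|T|}\,\E[N_{\psi_i}\mid T\subseteq W]\le2^de^H\,\E\psi_i^2 .
\]
So Lemma~\ref{lem:dom}, (\ref{eq:psi}) and the choices of $t$ and $\ell$ give
\begin{equation}\label{eq:dom}
\tot{G_i}\le\Gamma^rK,\qquad\tot{(\psi_i^2-G_i)_+}\le2\delta .
\end{equation}

\subsection{Step IV: Locality}
Let $k_1:=r\ell d$. Since $\ell\ge\Gamma d\,e^{H/r}$, we have $H\le k_1$ and $td\le\ell$.

\begin{lemma}\label{lem:local}
There are $k_2=O(k_1^2)$ and functions $0\le G_i'\le G_i$ with $\tot{G_i-G_i'}\le\delta$, such that for every fixed $Y$ the function $G_i'$ is a nonnegative combination of indicators of $k_2$-local events that do not involve $i$. If $p=\frac12$, these events are subcubes.
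\end{lemma}

\begin{proof}
Expand the recursion (\ref{eq:G}), using one pair $(\pi,R)$ at each level. This writes $G_i$ as an average, over the sequence of these pairs, of a sum of terms
\begin{equation}\label{eq:term}
2(2t)^h\prod_{l=1}^h(u_{j_l}^2+\gamma)\cdot\bigl((\varphi^{(h)})^{L_h}\bigr)^2,\qquad 0\le h<r,\quad j_1,\dots,j_h\in W.
\end{equation}
Here $\varphi^{(0)}=\psi_i$, $\varphi^{(l)}=(\varphi^{(l-1)})_{j_l}$, and $L_l$ is the union of the list of $\varphi^{(l)}$. Fix the sequence of pairs. The \emph{record} of a term consists of $j_1,\dots,j_h$ and the $h+1$ lists. It determines all the polynomials $\varphi^{(l)}$. We discard the terms whose last list is empty, since they vanish. In the remaining terms every list is nonempty.

Each monomial of $\varphi^{(l)}$ has the form $T\setminus\{j_1,\dots,j_l\}$, where $T$ is a monomial of $\psi_i$ containing $j_1,\dots,j_l$. In this way the lists of a record give a sequence of $v$ monomials of $\psi_i$, with $1\le v\le r\ell$. Let $U$ be their union. It contains $j_1,\dots,j_h$ and all the $L_l$, and $|U|\le k_1$.

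Call a monomial of $\varphi^{(l)}$ \emph{skipped} if it is not on the list of $\varphi^{(l)}$, and either it precedes the last entry of this list or the list has fewer than $\ell$ entries. A given record occurs if and only if $U\subseteq W$ and no skipped monomial is contained in $W$. Fix $Y$, and let $D$ be the event that $x$ contains none of the sets $T\setminus(U\cup Y)$ with $T$ skipped. Then the record occurs exactly on the union of the events
\begin{equation}\label{eq:atoms}
\{x_U=a\}\cap D,\qquad a\supseteq U\setminus Y.
\end{equation}
These do not involve $i$, and the term (\ref{eq:term}) is constant on each of them.

Let $G_i'$ be obtained by keeping only the terms for which $\mu(D)\ge e^{-k_2}$. If $k_2\ge k_1$, the events (\ref{eq:atoms}) that remain are $k_2$-local. If $p=\frac12$, then $Y=[n]$, so $D$ is either empty or the whole cube, and they are subcubes.

It remains to bound what was removed. The polynomial $(\varphi^{(h)})^{L_h}$ has at most $2^{\ell d}$ monomials, with coefficients of size at most $2^d(ed)^r$. So every term (\ref{eq:term}) is at most $e^{O(k_1)}$. Since $D$ does not depend on $x_U$, the probability that a given record occurs and has $\mu(D)<e^{-k_2}$ is at most $e^{-k_2}\Pr[U\subseteq W]$. A sequence of $v$ monomials comes from at most $2^vd^r$ records: one has to cut it into lists, and choose $j_1,\dots,j_h$ in its last member. Summing $\Pr[U\subseteq W]$ over all sequences of length $v$ gives $\E N_{\psi_i}^v$, which by (\ref{eq:count}) is at most $(2^{k_1}e^H)^{v-1}\E N_{\psi_i}$. Altogether
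\[
\tot{G_i-G_i'}\le e^{O(k_1^2)-k_2}\,\tot{N_{\psi_i}}\le e^{O(k_1^2)-k_2}.
\]
This is at most $\delta$ if $k_2$ is a large enough multiple of $k_1^2$.
\end{proof}

\subsection{Step V: Choosing the guard}
We have $(\partial_iF)^2\le2G_i'+e_i$, where
\[
e_i:=2(\psi_i^2-G_i')_++2(\partial_iF-\psi_i)^2 .
\]
By (\ref{eq:psi}), (\ref{eq:dom}) and Lemma~\ref{lem:local}, $\tot{e_i}\le12\delta$.

Let $\lambda:=(K/\delta)^2$. Choose $Y$ at random and write $G_i'=\sum_Aw_A1_A$ as in Lemma~\ref{lem:local}. Put each $A$ into $\cA_i$ independently with probability $1-e^{-\lambda w_A}$. By (\ref{eq:dom}), the expectation of $p\sum_i\sum_{A\in\cA_i}\mu(A)$ is at most $2\lambda\Gamma^rK$.

Given $x$ and $Y$, the probability that $x\notin\Omega_i$ is $e^{-\lambda G_i'}$. If $(\partial_iF)^2>2e_i$, then $G_i'\ge(\partial_iF)^2/4$. Since $ve^{-\lambda v^2/4}\le\lambda^{-1/2}$ for all $v\ge0$, we obtain in either case
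\[
(\partial_iF)^2e^{-\lambda G_i'}\le2e_i+\lambda^{-1/2}|\partial_iF| .
\]
So by (\ref{eq:L1}) the expectation of $\sigma^2\sum_i\E_x[(\partial_iF)^21_{[x\notin\Omega_i]}]$ is at most $25\delta$.

By Markov's inequality there is an outcome in which the two quantities are at most $6\lambda\Gamma^rK$ and $75\delta\le\epsilon/100$, respectively. This is a $k$-guard with
\[
k=\max(k_2,\,6\lambda\Gamma^rK)=\exp\bigl(O(\sqrt K\log^2K)\bigr),
\]
and Theorem~\ref{thm:boundary} is proved.

\subsection{Step VI: Finishing the proof}
Define an operator $\Pi_i$ by letting $\Pi_ig$ equal $g$ on $\Omega_i$, and the average of $g$ over $x_i$ off $\Omega_i$. As $\Omega_i$ does not depend on $x_i$, this is an orthogonal projection on $L_2(\mu)$. It is also the transition operator of step $i$ of the sweep. Theorem~\ref{thm:boundary} says that
\[
\Delta:=\sum_i\|F-\Pi_iF\|_2^2\le\epsilon/100.
\]

The projections need not commute, and we follow the proof of Gao's union bound \cite{Gao,OV}. Put $F_{n+1}:=F$ and $F_i:=\Pi_iF_{i+1}$, so that $F_1(x)=\E[F(z)\mid x]$. Let $X:=\langle F,F-F_1\rangle$. By the Pythagorean theorem,
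\[
\sum_i\|F_{i+1}-F_i\|_2^2=\|F\|_2^2-\|F_1\|_2^2=2X-\|F-F_1\|_2^2\le2X .
\]
The function $F_{i+1}-F_i$ is orthogonal to $\Pi_iF$. So by the Cauchy--Schwarz inequality,
\[
X=\sum_i\langle F-\Pi_iF,\,F_{i+1}-F_i\rangle\le\sqrt{2X\Delta}.
\]
Thus $X\le2\Delta$. Both $x$ and $z$ have distribution $\mu$, so $\E(F(x)-F(z))^2=2X\le4\Delta$. Finally,
\[
\Pr[f(x)\ne f(z)]=\E(f(x)-f(z))^2\le3\bigl(2\|f-F\|_2^2+4\Delta\bigr)\le\epsilon .
\]
This proves Theorem~\ref{thm:main}. \qed

\section{Concluding remarks}

\begin{itemize}
\item The forbidden sets in the local events that we construct have size at most $d=O(K\log K)$, which is much less than the definition allows.

\item Proposition~\ref{prop:lower} shows that the exponent $1/2$ is optimal for subcube guards at $p=\frac12$. We have not proved a matching lower bound for guards of general local events, and we do not know whether the factor $\log^2K$ is needed.

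\item The sweep finds its coordinates adaptively, while a pseudo-junta finds them all at once. We do not know whether, on the uniform cube, every function is close to a pseudo-junta of size $\exp(I_f^{1/2+o(1)})$.

\item It is natural to conjecture that circuits of any fixed depth $s\ge2$ and size $\exp\exp(I_f^{1/(s-1)+o(1)})$ approximate every function on the uniform cube. By \cite{RST} this would be optimal. The case $s=2$ is Friedgut's theorem and the case $s=3$ is Corollary~\ref{cor:list}. Our method does not reach $s=4$.
\end{itemize}

\end{document}
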